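\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\Bc}{\mathcal B}
\newcommand{\ep}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\begin{document}

\begin{center}
{\large CHAOTIC ADVECTION FOR STOKES FLOW\\ THROUGH A RANDOMLY PACKED COLUMN}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small{\bf Abstract.} We consider the steady Stokes flow through an infinite circular column filled with randomly placed equal beads. We prove that almost every streamline crossing the column has a positive Lyapunov exponent, bounded from below by a non-random constant. The beads must be small compared with the column and must not touch, but they need not be dilute. The result applies to the usual hard-core models at any intensity. For these media it answers the question of Lester, Metcalfe and Trefry whether chaotic advection is inherent to porous media flow. We reduce the problem to the flow past two beads in an empty pipe, which we study by an asymptotic expansion.}

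\section{Introduction}
The rate at which a solute mixes in a porous medium is set by the stretching of fluid elements inside the pores. In three dimensions that stretching can be exponential even when the flow is steady and has no inertia. Lester, Metcalfe and Trefry \cite{LMT} asked whether such chaotic advection is inherent to porous media flow, and argued that a disordered pore space is enough to produce it. We prove this for randomly packed columns.

Let $D$ be the unit disc and write $x=(x_1,y)\in\R\times D$. Fix $0<\kappa\le a\le 1/10$. A {\em packing} is a family of closed balls of radius $a$ (the beads) in $\R\times D$, at distance at least $\kappa$ from each other and from the wall. In the remaining domain $\Omega$ the velocity $u=(u_1,u_\perp)$ solves
\begin{equation}\label{stokes}
\begin{gathered}
-\Delta u+\nabla p=0,\quad \dv u=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,\\
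\int_{\Omega\cap\{x_1=s\}}u_1\,dy=1,\qquad
\sup_s\int_{\Omega\cap\{|x_1-s|<1\}}|\nabla u|^2<\infty .
\end{gathered}
\end{equation}
Let $\Phi_t$ be the flow of $u$, and put $X(t)=\Phi_t(x)$, $M(t)=D\Phi_t(x)$. The mean speed and the Lyapunov exponent per unit length are
\begin{equation}\label{limits}
v(x)=\lim_{t\to\infty}\frac{X_1(t)}t,\qquad
\lambda(x)=\lim_{t\to\infty}\frac{\log\|M(t)\|}{X_1(t)} .
\end{equation}
The question is whether $\lambda>0$ for a random packing. Three kinds of earlier results bear on it.
\begin{enumerate}
\item Exponential stretching was measured in random bead packs by Heyman et al.\ \cite{Hey} and Souzy et al.\ \cite{Sou}. It was computed for lattices of spheres by Turuban et al.\ \cite{Tur}.
\item In the theory of \cite{LMT,LDL,LHML}, chaos is attributed to stagnation and contact points on the solid boundary. For pore networks, the flow through a junction is replaced by an explicit model map. A linearized model with randomly oriented junctions gives an exponent close to $0.118$.
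\item The rigorous results go back to Furstenberg's theorem \cite{Fur} and to the invariance principle of Ledrappier \cite{Led} and Avila and Viana \cite{AV}, surveyed in \cite{Led2}. They cover stochastic flows \cite{Bax}, generic random products and skew products of conservative diffeomorphisms \cite{BM,OP}, and fluids driven by a force that is white in time \cite{BBP}.
\end{enumerate}
Cases 1 and 2 give no proof for (\ref{stokes}), and we know of none for any random packing. In case 3 the randomness is renewed in time, or the maps can be perturbed freely. For (\ref{stokes}), the map from one cross-section to another depends on all the beads, is only defined almost everywhere, and can be changed only by moving beads.

To separate the effect of a few beads from the rest of the medium, we use the auxiliary problem (\ref{stokes}) with finitely many beads. Far from them the flow tends to the Poiseuille flow $Ue_1$. We put
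$$U(y)=\frac2\pi(1-|y|^2),\qquad \mu=U\,dy .$$
A streamline crossing the pipe has limit positions $y(\pm\infty)\in D$, and we define the {\em scattering map}
\begin{equation}\label{scat}
S:\ y(-\infty)\mapsto y(+\infty).
\end{equation}
In section 3 we prove that, if $\lambda$ vanishes on streamlines carrying a positive flux, then the scattering maps of all pairs of beads preserve a common measurable structure. In section 4 we expand these maps with respect to $a$ and show that no such structure exists.

\section{Statement of the main result}
A {\em layer} consists of a length $L\ge1$ and a packing contained in $\{\kappa\le x_1\le L-\kappa\}$. Given a sequence of layers $\omega=(\omega_n)_{n\in\mathbb Z}$, we put them end to end, with $\omega_0$ starting at $x_1=0$. A {\em pair} is a packing of two beads whose centres are less than $1/2$ apart. We assume the following.
\begin{itemize}
\item[(A1)] The layers are independent and identically distributed, and $\E L<\infty$.
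\item[(A2)] A layer is empty with positive probability.
\item[(A3)] For every pair and every $\ep>0$, with positive probability a layer has exactly two beads and they are $\ep$-close to an axial translate of that pair.
\end{itemize}

\begin{theorem}\label{main}
There is an absolute constant $a_0>0$ with the following property. Let $0<\kappa\le a\le a_0$ and assume (A1)--(A3). Then there is a non-random $\lambda_0>0$ such that, almost surely, for almost every $x\in\Omega$ with unbounded trajectory, the limits (\ref{limits}) exist and
$$v(x)>0,\qquad \lambda(x)\ge\lambda_0 .$$
These trajectories carry the whole flux.
\end{theorem}

\begin{corollary}\label{lines}
Almost surely, for almost every such $x$ and almost every direction $e$, the length of $\Phi_t(I)$ grows exponentially for every open segment $I\subset\Omega$ through $x$ parallel to $e$.
\end{corollary}

\begin{example}\rm
Take a Poisson process of any intensity in $\{|y|<1-a-\kappa\}$. Thin it to the minimal distance $2a+\kappa$ by one of Mat\'ern's rules, or by random sequential addition, and use the remaining points as centres. Cut the column in the middle of every slab $j<x_1<j+1$, $j\in\mathbb Z$, that contains no Poisson point. The pieces satisfy (A1)--(A3). The same holds for the hard-sphere Gibbs state at any activity, which regenerates at empty slabs.
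\end{example}

\begin{example}\rm
Randomness alone is not enough. If all centres lie on the axis, the stream function and the polar angle are conserved, and $\lambda=0$. Single beads are of no use in (A3) either, since for one bead the fore-and-aft symmetry gives $S=\mathrm{id}$.
\end{example}

\begin{remark}\rm
The constant $\lambda_0$ is not explicit. The proof uses empty stretches of the column, however rare, so it does not cover jammed packings. It also uses the exponential decay of disturbances along the column. The case of a medium filling $\R^3$ remains open.
\end{remark}

\section{The flow in the random column}
\subsection{Statement of the result}
In this section $a$ need not be small. An invertible $2\times2$ matrix acts on the projective line $\PP$, and on measures on $\PP$ by push-forward.

\begin{theorem}\label{reduction}
Assume (A1)--(A3). Almost surely, the unbounded trajectories carry the whole flux, and on almost all of them the limits (\ref{limits}) exist with $v>0$. There are $\lambda_*>0$ and measurable sets $Z_s\subset D$, $0\le s<\lambda_*$, such that:
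\begin{itemize}
\item[(i)] almost surely, the streamlines with $\lambda\le s$ carry the flux $\mu(Z_s)$;
\item[(ii)] $Z_s$ is invariant, up to a null set, under the scattering map of every pair;
\item[(iii)] there is a measurable family $(m_y)_{y\in Z_0}$ of probability measures on $\PP$ such that, for every pair, $DS(y)\,m_y=m_{S(y)}$ for almost every $y\in Z_0$.
\end{itemize}
\end{theorem}

\subsection{Study of the velocity field}
We begin with an estimate of Saint-Venant type, proved by the method of Ladyzhenskaya and Solonnikov \cite{LS}. The constants $C,c>0$ depend only on $a$ and $\kappa$.

\begin{lemma}\label{sv}
For every packing, (\ref{stokes}) has a unique solution. It extends to $\R^3$ with $\|u\|_{C^4}\le C$. If two packings coincide in $\{|x_1-s|<r\}$, their extended velocities satisfy
\begin{equation}\label{decay}
\|u-u'\|_{C^4(\{|x_1-s|<1\})}\le Ce^{-cr}.
\end{equation}
\end{lemma}
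{\bf Proof.} An $H^1$ field that is solenoidal in a bead has a solenoidal extension from the bead, of comparable norm, supported in the $\kappa/2$-neighbourhood of the bead. Subtracting these extensions from $Ue_1$ gives a solenoidal field $u^0$ with unit flux, zero on $\partial\Omega$ and uniformly bounded in $H^1_{loc}$.

We apply the same correction to Bogovski\u{\i}'s solution of the divergence equation in $(s,s+1)\times D$ \cite[Ch.~III]{Gal}. It shows that any $g\in L^2$ with zero mean, supported in $\Omega\cap\{s<x_1<s+1\}$, is the divergence of a field in $H^1_0(\Omega\cap\{s-1<x_1<s+2\})$ of norm at most $C\|g\|_{L^2}$.

Suppose that, in $\Omega\cap\{|x_1-s|<r+2\}$, the field $w$ is solenoidal, has zero flux, vanishes on $\partial\Omega$ and solves $-\Delta w+\nabla q=\dv\mathcal F$. Put $I(r)=\int_{|x_1-s|<r}|\nabla w|^2$. Let $\chi(x_1)$ be a cut-off equal to $1$ for $|x_1-s|<r$ and to $0$ for $|x_1-s|>r+1$. Since the flux is zero, $\chi'w_1$ has zero mean on both transition slabs, so $\chi'w_1=\dv\tilde w$ as above. Testing with $\chi w-\tilde w$ and using Poincar\'e's inequality in $D$ we get
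$$I(r)\le C\,[I(r+2)-I(r-1)]+C\int_{|x_1-s|<r+2}|\mathcal F|^2 .$$
Hence, with some $\vartheta<1$,
\begin{equation}\label{hole}
I(r-1)\le\vartheta I(r+2)+C\int_{|x_1-s|<r+2}|\mathcal F|^2 .
\end{equation}
Let $\mathcal F$ be $\nabla u^0$ truncated to $|x_1|<n$, and solve for $w$ by the Lax--Milgram lemma. Iterating (\ref{hole}) bounds $I(1)$ uniformly in $s$ and $n$. A weak limit gives a solution $u=u^0+w$.

With $\mathcal F=0$, (\ref{hole}) gives uniqueness, and also $I(3)\le Ce^{-cr}$ for $w=u-u'$. We conclude by the local regularity estimates \cite[Ch.~IV]{Gal}, using a fixed local linear extension operator across each sphere and across the wall. $\clubsuit$

\medskip
By compactness and uniqueness, the velocity of a pair depends continuously on the two centres, locally in $C^3$ inside the fluid.

Consider a plane $\{x_1=s\}$ at a large distance $r$ from all beads. We compare $u$ with $Ue_1$. Both vanish on the wall, where $U$ has a simple zero, so (\ref{decay}) gives $\|(u-Ue_1)/U\|_{C^3(\overline D)}\le Ce^{-cr}$. We fix $h$ so that $|u-Ue_1|\le U/2$ when $r\ge h$, and we call such planes {\em sections}. There the streamlines solve
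\begin{equation}\label{ode}
\frac{dy}{dx_1}=b(x_1,y),\qquad b=\frac{u_\perp}{u_1},\qquad \|b(s,\cdot)\|_{C^3(\overline D)}\le Ce^{-cr}.
\end{equation}
The field $b$ is tangent to $\partial D$, because $\dv u=0$ forces the normal component of $u$ to vanish to second order at the wall.

A section is crossed in the positive direction only, and it carries the probability measure $u_1\,dy$. The flow preserves volume, so the mean transit time from one section to another is at most the volume between them. Thus the transit map is a diffeomorphism between open sets of full measure, and it preserves the flux. Together with (\ref{ode}), this shows that (\ref{scat}) is a $\mu$-preserving $C^3$ diffeomorphism between open subsets of $D$ of full measure.

We may assume that no layer has a bead within distance $h$ of its ends. Indeed, split the sequence into words of $2k$ layers, $k\ge h$, and cut only in the middle of the words that are entirely empty. The new layers satisfy (A1)--(A3), and our assertions do not depend on the choice of the origin. The initial face $\Sigma_n$ of the $n$-th layer is then a section.

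Let $P_\omega:\Sigma_0\to\Sigma_1$ be the transit map, $\tau$ the transit time and $\sigma$ the shift. We identify every section with $D$, and write $\mu_\omega=u_1(0,y)\,dy$. The map
$$F(\omega,y)=(\sigma\omega,P_\omega y)$$
is invertible and preserves the probability measure $\mathbf P(d\omega)\,\mu_\omega(dy)$.

\begin{lemma}\label{osel}
For almost every $(\omega,y)$ there are $F$-invariant numbers $v>0$, $\lambda\ge0$ such that the trajectory of $(0,y)$ satisfies
$$\frac{X_1(t)}t\to v,\qquad \frac{\log\|M(t)^{\pm1}\|}{|X_1(t)|}\to\lambda\qquad\text{as }|t|\to\infty .$$
\end{lemma}
{\bf Proof.} The mean of $\tau$ is at most $\pi\E L$, and $\|M(t)^{\pm1}\|\le e^{C|t|}$. So Oseledets' theorem applies to the cocycle $M(\tau)$ over $F$. Its determinant is $1$. It maps $u$ to $u$, and by recurrence this direction has exponent $0$. The exponents are therefore $\Lambda,0,-\Lambda$.

By Birkhoff's theorem, $\Sigma_n$ lies at $x_1=n\E L+o(n)$ and is reached at time $n\bar\tau+o(n)$. Here $\bar\tau<\infty$, and $\bar\tau>0$ since $u$ is bounded. The claim follows with $v=\E L/\bar\tau$ and $\lambda=\Lambda/\E L$. $\clubsuit$

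\medskip
Every unbounded trajectory crosses some $\Sigma_n$, so this proves the first assertion of theorem \ref{reduction}.

\subsection{Comparison of two packings}
Put $\lambda_*=c/20$, with $c$ from (\ref{decay}). For an arbitrary packing, we call $x\in\Omega$ {\em tame} if $X_1(t)/t$ has a positive limit $v$ as $t\to+\infty$ and
$$\lambda^+(x):=\limsup_{t\to+\infty}\frac{\log\max(\|M(t)\|,\|M(t)^{-1}\|)}{X_1(t)}<\lambda_* .$$
Tame trajectories survive any change of the medium upstream. The map $W$ below is a wave operator as in \cite{Nel}. It plays the role of the non-uniform holonomies of Viana \cite{Via}. Primes refer to the second packing.

\begin{lemma}\label{wave}
Let two packings coincide in $\{x_1>-r\}$, $r\in\R$. For every tame $x\in\Omega$ there is a unique point $Wx\in\Omega'$ whose trajectory satisfies
\begin{equation}\label{asym}
|X'(t)-X(t)|=O(e^{-\frac34cX_1(t)}),\qquad t\to+\infty .
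\end{equation}
Moreover:
\begin{itemize}
\item[(i)] $\dot W(x)=\lim_{t\to+\infty}M'(t)^{-1}M(t)$ exists, is invertible and maps $u(x)$ to $u'(Wx)$;
\item[(ii)] $W$ is a volume preserving bijection between the two sets of tame points, it commutes with the flows, and it preserves $\lambda^+$;
\item[(iii)] if the first packing and $x$ are fixed and $r\to+\infty$, then $Wx\to x$ and $\dot W(x)\to I$, uniformly with respect to the second packing.
\end{itemize}
\end{lemma}
{\bf Proof.} Put $\gamma=cv/20$, and let $K$ denote constants that depend on $x$ and on the first packing. For $t\ge0$ we have $\|M^{\pm1}\|\le Ke^{\gamma t}$. By (\ref{decay}), the $C^1$ norm of $u-u'$ on the unit ball around $X(t)$ is at most $\delta e^{-19\gamma t}$, where $\delta=Ke^{-cr}$.

The curve $X'=X+Mz$ is a trajectory of $u'$ if and only if
$$\dot z=N(t,z):=M^{-1}\big[u'(X+Mz)-u(X)-\nabla u(X)Mz\big].$$
For $|Mz|<1$,
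$$|N|\le K(\delta e^{-18\gamma t}+e^{3\gamma t}|z|^2),\qquad
|\partial_zN|\le K(\delta e^{-17\gamma t}+e^{3\gamma t}|z|).$$
For $t_0\le T\le\infty$ consider the equation
\begin{equation}\label{fix}
z(t)=-\int_{\min(t,T)}^TN(s,z(s))\,ds,\qquad t\ge t_0,
\end{equation}
in the ball $\sup_{t\ge t_0}e^{10\gamma t}|z(t)|\le\rho$. The right-hand side is bounded by $K(\delta+\rho^2)e^{-17\gamma t}$, and its Lipschitz constant is at most $K(\delta+\rho)e^{-7\gamma t_0}$. For $\rho=1$ and every large $t_0$ we get a unique solution $z_T$. Also $z_T-z_\infty=O(e^{-7\gamma T})$ in the weighted norm.

The trajectory $X'=X+Mz_\infty$ satisfies (\ref{asym}), and we put $Wx=X'(0)$. Any trajectory satisfying (\ref{asym}) solves (\ref{fix}) with $T=\infty$ and lies in the ball for large $t_0$. This gives uniqueness. Since $z_T(T)=0$,
\begin{equation}\label{moller}
Wx=\lim_{T\to\infty}\Phi'_{-T}\Phi_T(x).
\end{equation}
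For large $T$ we have $\Phi_T(x)\in\Omega'$, so $Wx\in\overline{\Omega'}$. Boundary points do not move, so $Wx\in\Omega'$.

The matrix $Q=M^{-1}M'$ solves
$$\dot Q=M^{-1}[\nabla u'(X')-\nabla u(X)]M\,Q ,$$
and the coefficient is $O(e^{-14\gamma t})$. So $Q$ has an invertible limit. Furthermore
$$M'^{-1}Mu(x)-u'(Wx)=M'^{-1}[u(X)-u'(X')]\to0 .$$
This proves (i). It also shows that $Wx$ is tame, with the same $v$ and $\lambda^+$.

By uniqueness, $W$ commutes with the flows, and exchanging the packings gives its inverse. The map $\Phi'_{-T}\Phi_T$ preserves volume on $\{x\in\Omega:\Phi_T(x)\in\Omega'\}$. Thus (\ref{moller}) and Fatou's lemma give $\int\varphi\circ W\le\int\varphi$ for every continuous $\varphi\ge0$, the first integral being over the tame points. The same holds for $W^{-1}$, and (ii) follows.

For small $\delta$ we may take $t_0=0$ and $\rho=\sqrt\delta$. Then $|Wx-x|\le\sqrt\delta$, and the coefficient in the equation for $Q$ is at most $K\sqrt\delta e^{-7\gamma t}$. This proves (iii). $\clubsuit$

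\medskip
By uniqueness, $W$ and $\dot W$ obey the chain rule for three packings. By (\ref{moller}) they are measurable jointly in $x$ and the packings.

All packings used below have sections arbitrarily far in both directions. We represent a streamline by its point on a section, and identify $\R^3/\R u$ with the plane of the section. Volume is the product of flux and time. Hence $W$ induces a flux preserving bijection, up to null sets, between the tame parts of any section of the first packing and any section of the second. The matrix $\dot W$ induces an invertible $2\times2$ matrix. We write $W_*$ for the resulting push-forward of measures on $D\times\PP$.

The same statements hold for $t\to-\infty$ and packings that coincide upstream. We distinguish the two cases by $W^+$ and $W^-$.

\subsection{An invariance principle}
We need a version of Ledrappier's theorem \cite{Led}. Our change of frame will be $\dot W$, for which we have no integrability, so we give a proof that requires none. As in \cite{Fur,Led}, it is an entropy argument.

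\begin{lemma}\label{ip}
Let $F$ be an invertible measure preserving map of a standard probability space $Z$. Let $A:Z\to GL_2(\R)$ generate a cocycle with $\log\|(A^n)^{\pm1}\|=o(|n|)$ almost everywhere as $|n|\to\infty$. Then there is a measurable family $m$ of probability measures on $\PP$ such that $Am=m\circ F$ and the following holds.

Let $\Bc$ be a $\sigma$-algebra such that $F^{-1}\Bc\subset\Bc$ and the $F^n\Bc$ generate all measurable sets. Let $\Theta:Z\to GL_2(\R)$ be measurable. If $B=(\Theta\circ F)A\Theta^{-1}$ is $\Bc$-measurable, then so is $\Theta m$.

The same $m$ has this property for the inverse cocycle over $F^{-1}$.
\end{lemma}
{\bf Proof.} The Euclidean structures on $\R^2$, up to a factor, form the hyperbolic plane $(\mathbb H,d)$ of curvature $-1$. The group $GL_2(\R)$ acts on it by isometries. Each $q\in\mathbb H$ has its normalized angular measure $\nu_q$ on $\PP$. This map is equivariant and $\nu_{q'}\le e^{d(q,q')}\nu_q$.

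For $0<\ep<1$ let $q_\ep:Z\to\mathbb H$ be given by the Lyapunov form $\zeta\mapsto\sum_{n\in\mathbb Z}e^{-\ep|n|}|A^n\zeta|^2$. Then $d(Aq_\ep,q_\ep\circ F)\le\ep$. Let $m$ be a weak$^*$ limit of $\nu_{q_\ep}$ in the dual of $L^1(Z;C(\PP))$, along a sequence $\ep\to0$. Then $Am=m\circ F$. The construction is symmetric in time, so it is enough to treat $F$.

Let $k_q$ be the probability density on $\mathbb H$ proportional to $e^{-2d(q,\cdot)}$. It has a finite first moment, and by rotational symmetry
\begin{equation}\label{mean}
\int k_q(q')\,\nu_{q'}\,dq'=\nu_q .
\end{equation}
Put $o=\Theta q_\ep$, so that $d(Bo,o\circ F)\le\ep$. Put $\rho=\E[k_o\,|\,\Bc]$. This is a mixture of the densities $k_q$, so $\log\rho$ is $2$-Lipschitz on $\mathbb H$. Hence the functions
$$g=\int_{\mathbb H}k_o\log\rho,\qquad j=\int_{\mathbb H}k_{Bo}\log\frac{B\rho}{\rho\circ F}$$
are finite almost everywhere on $Z$. Here $B\rho$ is the image of $\rho$ under the isometry $B$.

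We have $|k_{Bo}-k_{o\circ F}|\le C\ep\,k_{o\circ F}$, and $k_{Bo}-k_{o\circ F}$ has integral zero. With the Lipschitz bound this gives
\begin{equation}\label{cob}
|j-(g-g\circ F)|=\Big|\int(k_{Bo}-k_{o\circ F})\log(\rho\circ F)\Big|\le C\ep .
\end{equation}
Both $B\rho$ and $\rho\circ F$ are $\Bc$-measurable, and $\E[k_{Bo}|\Bc]=B\rho$. Therefore
$$\E j^-\le\E\int k_{Bo}\,\frac{\rho\circ F}{B\rho}=1,$$
and by Pinsker's inequality
$$\E j=\E\int B\rho\,\log\frac{B\rho}{\rho\circ F}\ge\frac12\,\E\|B\rho-\rho\circ F\|_{L^1}^2 .$$

By (\ref{cob}), $(g-g\circ F)^-$ is integrable. If $g_n$ is $g$ truncated at $\pm n$, then $g_n-g_n\circ F$ has mean zero and is at least $-(g-g\circ F)^-$. Fatou's lemma gives $\E(g-g\circ F)\le0$. So $\E j\le C\ep$ and
$$\E\|B\rho-\rho\circ F\|_{L^1}\le C\sqrt\ep .$$
By (\ref{mean}), $\int\rho(q)\nu_q\,dq=\E[\Theta\nu_{q_\ep}|\Bc]$. Passing to the weak$^*$ limit, we see that $\bar m=\E[\Theta m|\Bc]$ satisfies $B\bar m=\bar m\circ F$.

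Finally, $\Theta m=(B^n\Theta m)\circ F^{-n}$, and $B^n$ is $\Bc$-measurable for $n\ge0$. Thus
$$\E[\Theta m\,|\,F^n\Bc]=(B^n\bar m)\circ F^{-n}=\bar m .$$
The martingale convergence theorem gives $\Theta m=\bar m$. $\clubsuit$

\subsection{Proof of theorem \ref{reduction}}
Write $\omega=(\eta,\xi)$, with $\eta=(\omega_n)_{n<0}$ and $\xi=(\omega_n)_{n\ge0}$. We regard $\eta$ and $\xi$ as packings whose other half is empty. We first take $s=0$. If $Z=\{(\omega,y):\lambda=0\}$ is a null set we put $Z_0=\emptyset$, so assume that it is not.

\medskip
{\em Step 1. Separation of the two halves.} We apply lemma \ref{ip} on $Z$, with the normalized measure, to $A=DP_\omega(y)$. This is the action of $M(\tau)$ on $\R^3/\R u$. On sections $|u|\le3u_1$, so lemma \ref{osel} gives the required growth bound. We obtain a family $m_{\omega,y}$ and define measures on $D\times\PP$ by
$$\hat m_\omega=\int_{\{y:\,\lambda(\omega,y)=0\}}\delta_y\otimes m_{\omega,y}\;\mu_\omega(dy).$$
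They satisfy $(P_\omega)_*\hat m_\omega=\hat m_{\sigma\omega}$, where a diffeomorphism acts on $D\times\PP$ through its derivative.

Let $y'$ be the image of $y$ under the map $W^+$ from the packing $\omega$ to the packing $\xi$, read on $\Sigma_0$. Let $\Theta$ be the corresponding $2\times2$ matrix, and let $\Bc$ be generated by $(\xi,y')$.

By the chain rule, $y'\circ F$ is obtained from $y'$ by the map $W^+$ from $\xi$ to the packing $\xi$ with its first layer emptied, read on $\Sigma_1$. The matrix of that map is $B=(\Theta\circ F)A\Theta^{-1}$. So $F^{-1}\Bc\subset\Bc$ and $B$ is $\Bc$-measurable. The $\sigma$-algebras $F^n\Bc$ together determine $\omega$ and $y'$, hence also $y$. By lemma \ref{ip}, $\Theta m$ is a function of $(\xi,y')$.

By lemmas \ref{osel} and \ref{wave}, the map $y\mapsto y'$ sends the restriction of $\mu_\omega$ to $\{\lambda=0\}$ onto the flux measure of $\xi$ restricted to its tame points with $\lambda^+=0$. The latter measure depends only on $\xi$. The same reasoning applies backward in time. So there are measures $\hat m^+_\xi$ and $\hat m^-_\eta$, each depending on one half only, such that almost surely
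$$\hat m_\omega=W^+_*\hat m^+_\xi=W^-_*\hat m^-_\eta .$$
Here and below $W^\pm$ go from the half-empty packings to the full one.

Now write $\omega=(\eta,w,\xi)$, with a word $w$ of $n$ layers in the middle. Let $P$ be the transit map from $\Sigma_0$ to $\Sigma_n$. Then, almost surely,
\begin{equation}\label{glue}
P_*W^-_*\hat m^-_\eta=W^+_*\hat m^+_\xi ,
\end{equation}
with $W^-$ read on $\Sigma_0$ and $W^+$ on $\Sigma_n$. The three parts are independent. By Fubini's theorem we can fix $(\eta,\xi)$ such that (\ref{glue}) holds for all $n$ and almost all $w$. The mass of $\hat m_\omega$ is shift invariant, hence almost surely constant, and we may assume that $\hat m^-_\eta$ has that mass.

\medskip
{\em Step 2. Isolation of a pair.} Take any pair, with scattering map $S$. By (A2) and (A3), for every $j$ there is a word $w_j$ satisfying (\ref{glue}) of the following form: $j$ empty layers, one layer $1/j$-close to a translate of the pair, and $j$ empty layers.

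The packing $(\eta,w_j,\xi)$ coincides with $\eta$ in $\{x_1<j\}$. By lemma \ref{wave}(iii) and (\ref{decay}), the map induced by $W^-_j$ on $D\times\PP$ tends to the identity at $\hat m^-_\eta$-almost every point. The same is true at the other end. Thus, weakly,
$$(W^-_j)_*\hat m^-_\eta\to\hat m^-_\eta,\qquad (W^+_j)_*\hat m^+_\xi\to\hat m^+_\xi .$$

Let $T^-$ be the map $y(0)\mapsto y(+\infty)$ for $\eta$, and $T^+$ the map $y(-\infty)\mapsto y(0)$ for $\xi$. By (\ref{ode}) they are flux preserving diffeomorphisms of $D$. We claim that
\begin{equation}\label{conv}
P_j\to P_\infty:=T^+\circ S\circ T^-
\end{equation}
in $C^1$ on compact subsets of the domain of $P_\infty$, and likewise for the inverses.

Indeed, fix a large $R$. Consider the two stretches that are at distance more than $R$ from $\Sigma_0$, from the two beads and from $\Sigma_{2j+1}$. By (\ref{ode}), their transit maps are $O(e^{-cR})$-close to the identity in $C^2(\overline D)$, uniformly in $j$. The three remaining stretches have bounded length. On them the velocity converges, after translation and locally in $C^3$, to that of $\eta$, of the pair and of $\xi$. Letting $j\to\infty$ and then $R\to\infty$ gives (\ref{conv}).

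We test (\ref{glue}) with continuous functions compactly supported over the range of $P_\infty$. The domain and the range of $P_\infty$ have full measure, so in the limit
$$S_*\,T^-_*\hat m^-_\eta=(T^+)^{-1}_*\hat m^+_\xi .$$
The same argument with an empty middle layer gives this identity with $S=\mathrm{id}$. Hence $\hat m=T^-_*\hat m^-_\eta$ is invariant under the scattering map of every pair. It has the form $\int_{Z_0}\delta_y\otimes m_y\,\mu(dy)$ with probability measures $m_y$. This proves (i)--(iii) for $s=0$.

For $0<s<\lambda_*$ we repeat the argument with the sets $\{\lambda\le s\}$ and without the factor $\PP$. Lemma \ref{ip} is not needed then, since $W^+$ preserves $\lambda^+$ and $W^-$ preserves its backward analogue. $\clubsuit$

\section{The flow past two beads}
\subsection{Statement of the result}
Rotating a pair about the axis by an angle $\phi$ changes its scattering map into $S_\phi=R_\phi\circ S\circ R_{-\phi}$. A {\em chain} of $k$ pairs is a family
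$$T_\phi=S^1_{\phi_1}\circ\dots\circ S^k_{\phi_k},\qquad\phi\in\R^k,$$
where $S^1,\dots,S^k$ are scattering maps of pairs. It is defined and of class $C^3$ on an open set of points $(y,\phi)$.

\begin{theorem}\label{rank}
There is an absolute constant $a_0>0$ such that for $0<\kappa\le a\le a_0$:
\begin{itemize}
\item[(i)] for every $y\in D$ there is a chain of two pairs such that $\phi\mapsto T_\phi(y)$ is defined and has rank $2$ at $\phi=0$;
\item[(ii)] there are $y_*\in D$ and a chain of five pairs such that $\phi\mapsto(T_\phi(y_*),DT_\phi(y_*))$ is defined and has rank $5$ at $\phi=0$.
\end{itemize}
\end{theorem}

\subsection{Expansion of the scattering map}
We recall two classical facts \cite[Ch.~V]{Gal}, \cite[Ch.~6]{HB}. Let $K$ be the union of the unit balls centred at $\pm\ell n/2$, where $|n|=1$. First, the exterior Stokes flow that equals a constant vector $\zeta$ on $K$ and vanishes at infinity satisfies
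$$w(x)=\mathcal E(x)\mathcal R\zeta+O(|x|^{-2}),$$
with the corresponding bounds for the derivatives. Here $\mathcal E$ is the Oseen tensor and $\mathcal R=R_\perp I+(R_\parallel-R_\perp)\,n\otimes n$ is the resistance matrix. Second,
$$R_\parallel=12\pi\Big(1-\frac3{2\ell}\Big)+O(\ell^{-2}),\qquad
R_\perp=12\pi\Big(1-\frac3{4\ell}\Big)+O(\ell^{-2}).$$
We fix $\ell\ge3$ with $R_\parallel\ne R_\perp$. We take $n=(e_1+e)/\sqrt2$, where $e$ is a unit vector orthogonal to $e_1$. The transverse part of $\mathcal Re_1$ is then a non-zero multiple of $e$.

For $z\in D$ put $x^0=(0,z)$. For small $a$, the set $x^0+aK$ is a pair for every $\kappa\le a$. Let $\Gamma(y,z)$ be the Green function of $\Delta^2$ in $D$ with clamped boundary conditions.

\begin{lemma}\label{expansion}
Fix $z$ and $e$. As $a\to0$, the scattering map of $x^0+aK$ satisfies
\begin{equation}\label{exp}
S=\mathrm{id}+a\,U^{-1}\nabla^\perp H+O(a^{3/2})
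\end{equation}
in $C^2$ on every compact subset of $\overline D\setminus\{z\}$, and it maps $\partial D$ to itself. The function $H$ is a non-zero multiple, independent of $a$, of $e^\perp\cdot\nabla_z\Gamma(\cdot,z)$.
\end{lemma}
{\bf Proof.} In this proof the constants do not depend on $a$ or $\kappa$. Take $\zeta=-U(z)e_1$ and $f=\mathcal R\zeta$. Let $G$ be the Stokes flow in the empty pipe, with zero flux and no slip, driven by the force $f\delta_{x^0}$. It decays exponentially, and near $x^0$ we have $G=\mathcal E(\cdot-x^0)f+g$ with $g$ smooth and solenoidal.

On a fixed small spherical shell around $x^0$, the field
$$w\big((x-x^0)/a\big)-a\,\mathcal E(x-x^0)f$$
is $O(a^2)$ together with its derivatives, and it has no flux through spheres. We cut it off in that shell, keeping it solenoidal, and call the result $r^a$.

The remainder $\varrho=u-Ue_1-aG-r^a$ has zero flux and vanishes on the wall. It solves the Stokes system with a force $O(a^2)$ supported in the shell. On the two beads
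$$\varrho=(U(z)-U(y))\,e_1-a\,g .$$
In the ball of radius $2\ell a$ around $x^0$, this field is solenoidal and of size $O(a)$, and its gradient is $O(1)$. Cutting it off at scale $a$ gives a solenoidal lifting of Dirichlet norm $O(a^{3/2})$. The energy estimate yields $\|\nabla\varrho\|_{L^2}=O(a^{3/2})$.

We now use local regularity, and (\ref{hole}) in the two empty halves of the pipe, where its constants are absolute. Outside any fixed ball around $x^0$, and up to the wall,
$$|\nabla^k(u-Ue_1-aG)|\le Ca^{3/2}e^{-c|x_1|},\qquad k\le4 .$$
Thus $u_1>0$ there, and $b=aG_\perp/U+O(a^{3/2}e^{-c|x_1|})$ in $C^3$ up to the wall. As before, $b$ is tangent to $\partial D$. Integrating $dy/dx_1=b$ we find that $S$ preserves $\partial D$ and
$$S=\mathrm{id}+aU^{-1}\bar G+O(a^{3/2}),\qquad \bar G=\int_{\R}G_\perp\,dx_1 .$$

The field $\bar G$ is solenoidal in $D$ and vanishes on $\partial D$. So $\bar G=\nabla^\perp H$ with $H=|\nabla H|=0$ on $\partial D$. We take the axial component of the curl of the equation for $G$ and integrate it in $x_1$. This gives
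$$-\Delta^2H=f_3\,\partial_2\delta_z-f_2\,\partial_3\delta_z .$$
Since $(f_2,f_3)$ is a non-zero multiple of $e$, the lemma follows. $\clubsuit$

\medskip
Let $(r,\theta)$ be polar coordinates in $D$ and $J$ the rotation by $\pi/2$. We have $\partial_\phi S_\phi(y)|_{\phi=0}=JS(y)-DS(y)Jy$, and $U$ is radial. For a chain of pairs of the above form, (\ref{exp}) therefore gives
\begin{equation}\label{deriv}
\partial_{\phi_i}T_\phi\big|_{\phi=0}=-aY_i+O(a^{3/2}),\qquad Y_i=U^{-1}\nabla^\perp\partial_\theta H_i ,
\end{equation}
in $C^1$ on compact subsets of $\overline D\setminus\{z_1,\dots,z_k\}$.

\begin{lemma}\label{span}
Let $\mathcal O$ be an open disc with closure in $\{1/2<|z|<1\}$, and let $|y|\le1/2$. Let $Q(\partial)\ne0$ be a differential operator of order at most $3$ with constant coefficients. Then $Q(\partial)H(y)\ne0$ for some $z\in\mathcal O$ and some $e$.
\end{lemma}
{\bf Proof.} Otherwise $\psi(z)=Q(\partial_y)\Gamma(y,z)$ is constant in $\mathcal O$. It is biharmonic in $D\setminus\{y\}$, so it is constant there. Derivatives of $\Gamma$ of order at most $3$ are locally integrable functions. Hence $0=\Delta^2\psi=Q(-\partial)\delta_y$, a contradiction. $\clubsuit$

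\subsection{Proofs of the theorems}
{\bf Proof of theorem \ref{rank}.} Let $0<|y|\le1/2$. A non-trivial linear combination of the five numbers
$$\partial^\alpha\partial_\theta H(y),\qquad 1\le|\alpha|\le2,$$
has the form $Q(\partial)H(y)$ with $Q$ of order at most $3$. Its principal symbol is the product of a non-zero polynomial and the symbol of $Jy\cdot\nabla$, so $Q\ne0$. By lemma \ref{span}, the jets $(Y(y),DY(y))$ of the fields $Y=U^{-1}\nabla^\perp\partial_\theta H$ with $z\in\mathcal O$ span a space of dimension $5$. Fix one such point $y_*$ and five pairs with independent jets. For small $a$, (\ref{deriv}) gives (ii).

In particular the vectors $Y(y)$ span $\R^2$. This also holds at $y=0$, because $\beta\cdot\nabla\partial_\theta H(0)=J\beta\cdot\nabla H(0)$ for $\beta\in\R^2$. By compactness and (\ref{deriv}), finitely many chains give (i) for all $|y|\le1/2$ and all small $a$.

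For $1/2\le r<1$ we take two pairs with $z=0$. With suitable directions $e$, and up to non-zero factors,
$$H_1=\beta(r)\cos\theta,\quad H_2=\beta(r)\sin\theta,\qquad \beta(r)=r\,(1-r^2+\log r^2).$$
Then $\det(Y_1,Y_2)$ is a non-zero multiple of $\beta\beta'/(rU^2)$.

We have $\beta<0$ on $(0,1)$. The derivative $\beta'=3-3r^2+\log r^2$ is concave in $r^2$, positive at $r=1/2$ and zero at $r=1$. So it is positive on $[1/2,1)$. Also $\beta(1)=0$ and $\beta''(1)=-4$. It follows that $\det(Y_1,Y_2)/(1-r)$ is continuous and has no zero on the closed annulus $1/2\le r\le1$.

By (\ref{deriv}), $a^{-2}\det\partial_\phi T_\phi|_{\phi=0}$ tends to $\det(Y_1,Y_2)$ in $C^1$ on that annulus. It vanishes for $r=1$, because $T_\phi$ preserves $\partial D$. So the convergence remains uniform after division by $1-r$. This gives (i) for $1/2\le r<1$ and small $a$.

Only finitely many choices of $(z,e)$ were used, so $a_0$ is an absolute constant. $\clubsuit$

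\medskip\noindent
{\bf Proof of theorem \ref{main}.} Properties (ii) and (iii) of theorem \ref{reduction} pass from scattering maps to chains. By Fubini's theorem they hold for almost every $(y,\phi)$.

We first show that $\mu(Z_s)$ is $0$ or $1$. Let $y_0\in D$ and take the chain from theorem \ref{rank}(i). The map $(y,\phi)\mapsto(y,T_\phi y)$ is a diffeomorphism near $(y_0,0)$. Hence $1_{Z_s}(y)=1_{Z_s}(y')$ for almost every $(y,y')$ in a neighbourhood of $(y_0,T_0y_0)$. So $1_{Z_s}$ is almost everywhere constant near $y_0$. Since $D$ is connected, the claim follows.

Suppose that $\mu(Z_0)=1$, and take the chain from theorem \ref{rank}(ii). Since $T_\phi$ preserves $\mu$, the map $(y,\phi)\mapsto(y,T_\phi y,DT_\phi(y))$ takes values in the $7$-dimensional manifold
$$\{(y,y',A):\ U(y')\det A=U(y)\}.$$
It is a diffeomorphism near $(y_*,0)$. So $Am_y=m_{y'}$ almost everywhere on an open subset of that manifold.

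By Fubini's theorem, there is a couple $(y,y')$ for which the matrices $A$ with this property form a set of positive measure. That set is a coset of the stabilizer of $m_y$ in $SL_2(\R)$. A closed subgroup of positive Haar measure is open, so the stabilizer is all of $SL_2(\R)$. But no probability measure on $\PP$ is invariant under $SL_2(\R)$. Therefore $\mu(Z_0)=0$.

By theorem \ref{reduction}(i), $\mu(Z_{1/n})\to\mu(Z_0)=0$. These numbers are $0$ or $1$, so $\mu(Z_{\lambda_0})=0$ for some $\lambda_0>0$. Almost surely, the streamlines with $\lambda\le\lambda_0$ carry no flux, and so they fill a set of zero volume. $\clubsuit$

\medskip\noindent
{\bf Proof of corollary \ref{lines}.} By Oseledets' theorem, for almost every $x$ with unbounded trajectory,
$$t^{-1}\log|D\Phi_t(x)e|\to v(x)\lambda(x)>0$$
for all $e$ outside a plane. By the theorems of Fubini and Lebesgue, for almost every such $(x,e)$ this limit is positive on a subset of positive length of any segment $I$ through $x$ parallel to $e$. It then exceeds some $\gamma>0$ on a subset of positive length. Fatou's lemma gives $e^{-\gamma t}\,\mathrm{length}\,\Phi_t(I)\to\infty$. $\clubsuit$

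\end{document}
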